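\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{exa}[equation]{Example}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\A{{\mathbb A}}
\def\X{{\mathbf X}}
\def\fa{{\mathfrak a}}
\def\fg{{\mathfrak g}}
\def\fh{{\mathfrak h}}
\def\fl{{\mathfrak l}}
\def\fq{{\mathfrak q}}
\def\ep{\varepsilon}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Counting Integral Points in Affine Homogeneous Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{\it Abstract}

Let $X=G/H$ be a closed orbit of a semi-simple group over a number field, with $H$ connected. If $N_G(H)/H$ is compact at the infinite places, we prove that the number of integral points of norm at most $T$ is asymptotic to $cT^a(\log T)^b$. Here $H$ may have rational characters, and no equi-distribution is assumed. For $G$ simply connected without compact factors, the main term is a weighted product of local densities twisted by the Brauer group, unless the points accumulate on a proper subvariety. This extends the formula of Wei and Xu. Without the compactness condition we show that an asymptotic formula need not exist. Nevertheless every orbit of every arithmetic group has $T^{a+o(1)}$ points of norm at most $T$, with $a$ rational.

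\bigskip

{\it MSC classification} : 11D45, 11G35, 11J87, 14F22, 20G30, 37A17

\bigskip

{\it Keywords} : integral point, homogeneous space, Brauer-Manin obstruction, subspace theorem.

\section{Introduction}

Duke, Rudnick and Sarnak \cite{DRS} reduced the counting of integral points on an affine homogeneous space $G/H$ to the distribution of translates of a closed $H$-orbit. They treated symmetric spaces for which this orbit has finite volume (see also \cite{EM} and \cite{BO}). Borovoi and Rudnick \cite{BR} compared the answer with the Hardy-Littlewood expectation, and Wei and Xu \cite{WX} expressed it as a sum over the Brauer group of products of local integrals. The proof in \cite{WX} requires that $H$ has no non-trivial rational characters, and beyond symmetric spaces it takes equi-distribution as a hypothesis. That hypothesis can fail, as Eskin, Mozes and Shah showed in \cite{EMS}. In this paper we remove both restrictions when $N_G(H)/H$ is compact at infinity, and we study what remains true for an arbitrary orbit.

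Let $F$ be a number field with ring of integers $o_F$, discriminant $D_F$, adeles $\A_F=F_\infty\times\A_f$ and set of infinite places $\infty_F$. Let $G$ be a connected reductive group acting linearly on $V=F^n$, and let
$$X=G\cdot x_0\cong G/H$$
be a closed orbit. Then $H$ is reductive, and we assume that it is connected. Let $\X$ be a separated scheme of finite type over $o_F$ with generic fiber $X$ and $\X(o_F)\neq\emptyset$. Fix any norm $|\cdot|$ on the real vector space $V(F_\infty)$ and put
$$N(\X,T)=\sharp\{x\in\X(o_F): |x|\le T\},\qquad X(F_\infty,T)=\{x\in X(F_\infty):|x|\le T\}.$$
The group of $G$-automorphisms of $X$ is $N_G(H)/H$. We consider semi-simple $G$ satisfying
\begin{equation}\label{cpt}
(N_G(H)/H)(F_\infty)\ \text{ is compact.}
\end{equation}
This holds for all symmetric spaces and for all $H$ of maximal rank.

Let $\widehat H$ be the Galois module of characters of $H$, let $\widehat H_F$ be the group of $F$-characters, and let $r$ be its rank. Let $L(s,\widehat H)=\prod_{v<\infty_F}L_v(s,\widehat H)$ be the Artin $L$-function. An invariant gauge form $\omega_X$ gives the Tamagawa measure on $X(\A_F)$, with components $d_v=L_v(1,\widehat H)^{-1}|\omega_X|_v$ for $v<\infty_F$ and
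$$d_{\infty_F}=\lim_{s\to1}(s-1)^rL(s,\widehat H)\cdot|D_F|^{-\dim X/2}\prod_{v\in\infty_F}|\omega_X|_v .$$

The characters of $H$ also produce a weight at infinity. Give $\fa={\rm Hom}(\widehat H_F,\R)$ the measure for which ${\rm Hom}(\widehat H_F,\Z)$ has covolume one. Under (\ref{cpt}) only finitely many maximal parabolic $F$-subgroups $P$ contain $H$. Let $w_P\in\bigwedge^*{\rm Lie}(G)$ span the top exterior power of the nilradical of ${\rm Lie}(P)$, and let $\chi_P$ be the character by which $H$ acts on $w_P$. If $H^1$ is the common kernel of $\widehat H_F$, then every $x\in X(F_\infty)$ lifts to some $y\in(G/H^1)(F_\infty)$ by Hilbert 90. Using Euclidean norms, put
$$\varpi(x)=\vol\Big\{u\in\fa:\ \chi_P(u)+\sum_{v\in\infty_F}[F_v:\R]\log\|y_vw_P\|\ge0\ \text{ for all }P\Big\}.$$
Another lift gives a translate of the same polytope. If $r=0$, then $\varpi=1$. This is a variant of the weight in Arthur's weighted orbital integrals \cite{Ar}.

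\begin{definition} Regard $\xi\in Br(X)$ as a function with values in the roots of unity on each $X(F_v)$, by means of the local invariants. Put
$$N_v(\X,\xi)=\int_{\X(o_{F_v})}\xi\,d_v\quad(v<\infty_F),\qquad N_{\infty_F}(X,T,\xi)=\int_{X(F_\infty,T)}\varpi\,\xi\,d_{\infty_F}.$$
\end{definition}

Our main result is the following.

\begin{thm}\label{main} Let $G$ be semi-simple and assume (\ref{cpt}).

1). There are $c>0$, a rational number $a\ge0$ and an integer $b\ge0$ such that $N(\X,T)\sim c\,T^a(\log T)^b$ as $T\to\infty$.

2). Suppose moreover that $G$ is simply connected, that $G'(F_\infty)$ is non-compact for every $F$-simple factor $G'$, and that $H\ne G$. Assume one of the following:

(a) $G$ is almost $F$-simple and $H$ is the fixed group of an involution;

(b) every proper closed subvariety of $X$ contains only $o(N(\X,T))$ of the points counted by $N(\X,T)$.

\noindent Then, as $T\to\infty$,
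$$N(\X,T)\sim\sum_{\xi\in Br(X)/Br(F)}\Big(\prod_{v<\infty_F}N_v(\X,\xi)\Big)\cdot N_{\infty_F}(X,T,\xi).$$
\end{thm}

Case (a) with $r=0$ is the main theorem of \cite{WX}. Condition (b) is necessary if the formula is to hold with arbitrary congruence conditions, because a proper subvariety has measure zero in $X(F_v)$.

The closest earlier work is that of R. Zhang \cite{Z2}, \cite{Z3}. He proved 1) when $r=0$ and $Z_G(H)^\circ\subset H$. For $r>0$ the general results of \cite{Z3} count each point with a weight. The unweighted count for $r>0$ was known in special families: ternary quadrics \cite{OS}, \cite{XZ}, regular semi-simple matrices \cite{SZ}, \cite{Z0}, \cite{CD}, and examples in \cite{Z1} and \cite{Z3}. The main terms in \cite{XZ} and \cite{CD} are given by local integrals.

Our second result needs no hypothesis on the group, the stabilizer or the orbit.

\begin{thm}\label{exponent} Let $\Gamma$ be an arithmetic subgroup of any linear algebraic group $G$ over $F$, and let $x_0$ be any $F$-rational vector in a representation of $G$. There is a rational number $a\ge0$ such that, for every $\ep>0$ and all large $T$,
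$$T^{a-\ep}\ll_\ep\sharp\{x\in\Gamma x_0:|x|\le T\}\ll T^a(\log T)^{[F:\Q]\dim G}.$$
In particular such bounds hold for $N(\X,T)$ without (\ref{cpt}).
\end{thm}

One would like Theorem \ref{main}, 1) to hold for every closed orbit. It does not, and it fails already in the smallest dimension of $N_G(H)/H$ in which (\ref{cpt}) can fail.

\begin{thm}\label{counter} Let $F=\Q$.

1). There is an example with $G$ semi-simple and simply connected without compact $\Q$-factors and with $\dim N_G(H)/H=1$, in which $N(\X,T)$ is not asymptotic to any continuous function of $T$.

2). For every totally real irrational algebraic number $\beta$ there is an example with $G=SL_n$ and $H=1$ in which $N(\X,T)$ is not asymptotic to any continuous function. In this example $N(\X,T)\asymp T^a(\log T)^b$ for some $a,b$ if and only if the continued fraction of $\beta$ has bounded partial quotients.
\end{thm}

Thus, if the order of magnitude in Theorem \ref{exponent} were always $T^a(\log T)^b$, then $2\cos(2\pi/7)$ would have bounded partial quotients, contrary to expectation.

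The paper is organized as follows. Section \ref{sec.orbit} sets up coordinates at infinity, as in \cite{CLT} and \cite{Z2}. Theorem \ref{exponent} is proved in Section \ref{sec.exp}. Its lower bound combines the subspace theorem with quantitative non-divergence, an idea due to Breuillard and de Saxc\'e \cite{BS}. Pole orders of translated vectors are also used, for rational points, in \cite{TTT}. Section \ref{sec.mass} contains the mass formula, following \cite{BR}, \cite{WX} and \cite{CD}. In Section \ref{sec.main} we prove Theorem \ref{main}. We use the limit theorems of \cite{Z1} and polytopes of non-divergence, which were introduced in \cite{SZ}. The main point is to find the exact growth of the translated measure along every ray at infinity. Section \ref{sec.app} gives an application, and Theorem \ref{counter} is proved in Section \ref{sec.ex}.

\section{Orbits and charts}\label{sec.orbit}

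Choose a compact open subgroup $K\subset G(\A_f)$ which stabilizes $\prod_{v<\infty_F}\X(o_{F_v})$, and put $\Gamma=G(F)\cap K$. By Theorem 6.9 in \cite{BHC}, the set $\X(o_F)$ is a finite union of $\Gamma$-orbits. We count one orbit at a time, and by restriction of scalars we do this over $\Q$. Write
$$N(T)=\sharp\{x\in\Gamma x_0:|x|\le T\}.$$

For a linear $\Q$-group $L$, let $L^+$ be the identity component of $L(\R)$. Let $L_0$ be the identity component of the common kernel of the $\Q$-characters of $L^\circ$. Then $L_0$ has no non-trivial $\Q$-characters and $L^\circ/L_0$ is a split torus. An arithmetic subgroup of $L$ meets $L_0^+$ in a subgroup of finite index, which is a lattice in $L_0^+$ by \cite{BHC}. After splitting the orbit into finitely many pieces, we may assume that
$$G=G_0\subset SL_n\quad\text{and}\quad\Gamma\subset G^+\cap SL_n(\Z).$$
All representations $W$ are defined over $\Q$, and carry a Euclidean norm and a $\Gamma$-stable lattice $W(\Z)$. The operator norm of $g^{\pm1}$ on $W$ is bounded by a constant times a power of $\|g\|$.

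\begin{lem}\label{mahler} Let $0<\eta\le1$ and $g\in G(\R)$. If all non-zero vectors of $g\Z^n$ have length at least $\eta$, then $g=k\gamma$ with $\gamma\in\Gamma$ and $\|k\|\ll\eta^{-n}$.
\end{lem}

\begin{proof} Let $U$ be the unipotent radical of $G$ and $S$ a maximal $\Q$-split torus in a Levi subgroup. By reduction theory (\S\S12--13 of \cite{Bo}) and the compactness of $U(\R)/(\Gamma\cap U)$, one has $g=k\gamma$ with $k=csqu$. Here $s\in S^+$, the element $q$ lies in a fixed finite subset of $G(\Q)$, and $c\in G(\R)$, $u\in U(\R)$ are bounded.

Let $E'/E''$ be a factor in a composition series of the $G$-module $\Q^n$. Since $G$ acts on $E'$ with determinant one, the lattice $squ(\Z^n\cap E')$ has fixed covolume. By Minkowski's second theorem it contains a real basis of vectors of length $\ll\eta^{-n}$. As $U$ acts trivially on $E'/E''$, the image of this lattice there is $s\Lambda$, for one of finitely many rational lattices $\Lambda$. For a weight $\chi$ of $S$ on $E'/E''$, take a linear form $\ell\ne0$, integral on $\Lambda$, with $\ell(sx)=\chi(s)\ell(x)$. It is non-zero on one of the basis vectors, so $\chi(s)\ll\eta^{-n}$. Hence $\|s\|\ll\eta^{-n}$.
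\end{proof}

For $s\in\R_{\ge0}^k$ write $t=e^{-s}=(e^{-s_1},\dots,e^{-s_k})$.

\begin{lem}\label{chart} Let $Y$ be a smooth quasi-projective $\Q$-variety with a gauge form, and $Y^+$ a component of $Y(\R)$. Fix finitely many $\Q$-morphisms $\phi$ from $Y$ to normed vector spaces. Then $Y^+$ is covered by finitely many analytic charts $\kappa:(0,1]^k\times B\to Y^+$, with $B$ a compact box, which have the following properties.

1). In the coordinates $(t,z)=(e^{-s},z)$ the measure is $e^{\delta(s)}\omega\,ds\,dz$, and $1+|\phi|=e^{\lambda_\phi(s)}h_\phi$. Here $\delta$ and $\lambda_\phi$ are integral linear forms, $\lambda_\phi$ has non-negative coefficients, and $\omega$, $h_\phi$ are positive and continuous on $[0,1]^k\times B$.

2). Every regular function has an expansion $\sum_{m\in\Z^k}t^{-m}f_m(z)$, where the $f_m$ are analytic, the coordinates of the $m$ which occur are bounded above, and $\sum\sup_B|f_m|<\infty$.

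3). The map $\kappa$ is semi-algebraic over the field of real algebraic numbers.

4). There is a partition of unity subordinate to the charts (up to a null set), whose members $\varrho$ are continuous on $[0,1]^k\times B$ and not identically zero on $t=0$.
\end{lem}

\begin{proof} By Hironaka's theorem $Y$ has a smooth projective compactification $\overline Y$ over $\Q$, with strict normal crossing boundary, on which each $[\phi:1]$ is a morphism. Near a real point take \'etale coordinates $(t,z)$ over $\Q$ in which the boundary is $t_1\cdots t_k=0$. Invert them on a small polydisc, restrict to a rational box, divide it into orthants and rescale. Keep the orthants which lie in $Y^+$. The gauge form and the last homogeneous coordinate of $[\phi:1]$ have no zeros or poles on $Y$, so they are monomials in $t$ times units. This gives 1). Assertion 2) is the Laurent expansion, 3) is clear, and 4) follows from the compactness of $\overline Y(\R)$.
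\end{proof}

We shall also use Hoffman's bound \cite{Ho}. If a system $Mu\ge b$ of linear inequalities is solvable, and $u$ violates each inequality by at most $C$, then $u$ is within distance $O_M(C)$ of a solution.

\section{The growth exponent of an orbit}\label{sec.exp}

In this section $G=G_0$ and $x_0$ are arbitrary, and $H$ is the stabilizer of $x_0$. Put $Y=G/H_0$ and $\Gamma_0=\Gamma\cap H_0$, and let $Y^+$ be the image of $G^+$ in $Y(\R)$. The variety $Y$ has an invariant gauge form. Apply Lemma \ref{chart} to the map $y\mapsto yx_0$, and let $\lambda$ be the corresponding linear form in a chart $\kappa$.

For a non-zero $H_0$-fixed vector $w$ write $\kappa(t,z)w=\sum t^{-m}w_m(z)$, and put
$$\deg_sw=\max\{m\cdot s:\ w_m\not\equiv0\}\qquad(s\in\R^k_{\ge0}).$$
Only the exponents which are maximal for the product order matter, and they are finite in number by Dickson's lemma. Clearly
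\begin{equation}\label{degbound}\|\kappa(e^{-s},z)w\|\ll_we^{\deg_sw}.\end{equation}
For a representation $W$ define
$$\Sigma_W=\{s\in\R_{\ge0}^k:\ \deg_sw\ge0\ \text{ for all non-zero }w\in W(\Q)^{H_0}\}.$$

\begin{lem}\label{cone} The non-zero $w\in W(\Q)^{H_0}$ give only finitely many functions $s\mapsto\deg_sw$. Hence $\Sigma_W$ is a finite union of rational polyhedral cones. If $W$ is large enough, then $\lambda>0$ on $\Sigma_W\setminus\{0\}$.
\end{lem}

\begin{proof} For a subspace $E\subset W(\Q)^{H_0}$, consider the finitely many maximal exponents $m$ which occur for some vector of $E$. Outside the proper subspaces $\{w_m\equiv0\}$ the function $\deg w$ does not depend on $w$. The first assertion follows by induction on $\dim E$.

For the last assertion it suffices, by compactness, to exclude an $s\ne0$ which has $\lambda(s)=0$ and lies in every $\Sigma_W$. For each non-zero rational $H_0$-fixed vector $w$,
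$$e^{-R\deg_sw}\,\kappa(ce^{-Rs},z)w\longrightarrow\sum_{m\cdot s=\deg_sw}c^{-m}w_m(z)\qquad(R\to\infty).$$
Choose $(c,z)$ at which none of these countably many analytic functions vanishes, and write $\kappa(ce^{-Rs},z)=g_RH_0$. Then $g_Rx_0$ is bounded, and each $\|g_Rw\|$ is bounded below.

A $G$-stable space of generators of the ideal of $\overline{Gx_0}\setminus Gx_0$ gives an equivariant polynomial map $\pi$ over $\Q$ with exactly this zero set. Since $\pi(g_Rx_0)=g_R\pi(x_0)$ stays away from $0$, the points $g_Rx_0$ stay in a compact subset of the orbit. So $g_R=k_Rh_R$ with $k_R$ bounded and $h_R\in H^\circ(\R)$. The variety $G/H^\circ$ is quasi-affine, so every $\Q$-character $\chi$ of $H^\circ$ has a rational eigenvector in some representation of $G$ (see \cite{BHM}). Hence $|\chi(h_R)|$ is bounded below for every $\chi$, and therefore also above. Thus $g_RH_0$ stays in a compact subset of $Y(\R)$. This contradicts $s\neq0$.
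\end{proof}

Fix $W$ which is large enough for all the charts and contains every $\bigwedge^i(\bigwedge^j\Q^n)$. Define
$$a=\max_\kappa\ \max\{\delta(s):\ s\in\Sigma_W,\ \lambda(s)\le1\}.$$
This is a maximum over finitely many rational polytopes containing $0$, so $a\in\Q_{\ge0}$.

\begin{prop}\label{upper} $N(T)\ll T^a(\log T)^{\dim G}$.
\end{prop}

\begin{proof} Let $U$ be a small compact neighborhood of $1$ in $G^+$. The sets $U\gamma\Gamma_0$ with $\gamma\in\Gamma/\Gamma_0$ and $|\gamma x_0|\le T$ are disjoint in $G^+/\Gamma_0$, and each has measure $\vol(U)$. If $y\in Y^+$ lies under one of them, then $|yx_0|\ll T$, and $\|yw\|\gg_w1$ for every non-zero $w\in W(\Q)^{H_0}$. The fibers of $G^+/\Gamma_0\to Y^+$ have a fixed finite volume. So $N(T)$ is at most a constant times the measure of the set of such $y$.

Write $y=\kappa(e^{-s},z)$. Then $\lambda(s)\le\log T+O(1)$, and $\deg_sw\ge-O(1)$ by (\ref{degbound}). By Lemma \ref{cone} and Hoffman's bound, $s$ is within bounded distance of $\Sigma_W$. Hence $|s|\ll\log T$ and $\delta(s)\le a\log T+O(1)$. Now integrate $e^{\delta(s)}$.
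\end{proof}

For the lower bound we need a standard parametric form of the subspace theorem. Let $E$ be a $\Q$-vector space with a lattice $E(\Z)$. Let $\ell_i$ be a basis of linear forms with real algebraic coefficients, and let $d_i\in\Z$. The function $D(w)=\max\{d_i:\ell_i(w)\ne0\}$ defines an increasing filtration of $E(\R)$. For a subspace $E'$ with the induced filtration, put $D(E')=\sum_dd\cdot\dim{\rm gr}_dE'(\R)$.

\begin{lem}\label{schmidt} Suppose that $D(E')\ge0$ for all rational subspaces $E'$. Then for every $\ep>0$ and all small $\tau>0$ one has $\max_i|\ell_i(w)|\tau^{-d_i}\ge\tau^\ep$ for all non-zero $w\in E(\Z)$.
\end{lem}

\begin{proof} Suppose this fails for $w_\nu$ and $\tau_\nu\to0$. Take a rational subspace $E'$ of least dimension which contains $w_\nu$ for infinitely many $\nu$. Choosing coordinates on each ${\rm gr}_dE'$, we find a set $I$ of indices such that the $\ell_i$, $i\in I$, restrict to a basis of the forms on $E'(\R)$ and $\sum_Id_i=D(E')$. Then $\prod_I|\ell_i(w_\nu)|\le\tau_\nu^\ep$, while $\|w_\nu\|\le\tau_\nu^{-C}$. This is impossible if $\dim E'=1$. Otherwise Schmidt's subspace theorem \cite{Sc} says that the integral solutions of $\prod_I|\ell_i(w)|\le\|w\|^{-\ep/C}$ in $E'$ lie in finitely many proper rational subspaces. This contradicts the choice of $E'$.
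\end{proof}

A function $f$ is $(C,\alpha)$-good on a ball if, on every smaller ball $B$, the set where $|f|<\ep\sup_B|f|$ has measure at most $C\ep^\alpha\vol(B)$. We use two known facts.

\medskip

(G) Take a family of analytic functions on a ball which is compact in the $C^\infty$ topology and does not contain $0$. Then its members are $(C,\alpha)$-good on a smaller ball, with common constants. This is Proposition 3.4 in \cite{BKM}, since the orders of vanishing at the center are bounded.

(KM) Let $B$ be a ball, $\psi:3^nB\to SL_n(\R)$ a continuous map and $0<\eta\le1/n$. Suppose that for all $j$ and all non-zero $w\in\bigwedge^j\Z^n$, the function $\|\psi w\|$ is $(C,\alpha)$-good on $3^nB$ and $\sup_B\|\psi w\|\ge\eta$. Then on half of $B$ all non-zero vectors of $\psi\Z^n$ have length $\gg\eta$. The constant depends only on $C$, $\alpha$ and the dimensions. This is Theorem 5.2 in \cite{KM}.

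\begin{prop}\label{lower} $N(T)\gg_\ep T^{a-\ep}$ for large $T$.
\end{prop}

\begin{proof} We may assume $a>0$. Choose a chart and an integral $s\in\Sigma_W$ with $\delta(s)=a\lambda(s)>0$.

{\it Step 1: a family in $G^+$.} Choose a section $\sigma:Y^+\to G^+$ and a local parametrization $u\mapsto h(u)$ of $H_0^+$, both semi-algebraic over the real algebraic numbers. For $p=(c,z,u)$ in a small ball put
$$\psi(\tau,p)=\sigma(\kappa(c\tau^s,z))\,h(u).$$
The entries of $\psi$ are roots of separable polynomials over $\R[\tau,p]$, and they are continuous off a hypersurface. Near $(0,p_0)$ with $p_0$ generic, the leading coefficients, the discriminants and the equation of the hypersurface are powers of $\tau$ times units. We shrink the ball and replace $s$ by a multiple. By Puiseux's theorem, some $\tau^m\psi$ is then analytic up to and including $\tau=0$.

For a real vector $w$ in any representation, let $D(w)\in\Z$ be the order of the pole of $\psi(\tau,\cdot)w$ at $\tau=0$. The subspaces $\{D\le d\}$ are semi-algebraic over the real algebraic numbers, so they have algebraic bases. They are stable under $H_0$, because the points $h(u)$ are Zariski dense in $H_0$. If $w$ is fixed by $H_0$, then $D(w)=\deg_sw$.

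{\it Step 2: $D(E')\ge0$ for every rational subspace $E'$ of $E=\bigwedge^j\Q^n$.} The function $E'\mapsto\dim(E'(\R)\cap\{D\le d\})$ is supermodular. Summing over $d$ gives
$$D(E_1+E_2)+D(E_1\cap E_2)\le D(E_1)+D(E_2).$$
Hence there is a largest rational subspace $E'$ at which $D$ is minimal. If $E'=0$ we are done. Otherwise $E'$ is stable under $H_0(\Q)$, and so under $H_0$. As $H_0$ has no $\Q$-characters, it fixes a generator $w\in W(\Q)$ of the top exterior power of $E'$. The order of the pole of a wedge product is at most the sum of the orders. Therefore $D(E')\ge D(w)=\deg_sw\ge0$.

{\it Step 3: non-divergence.} Take an algebraic basis $e_i$ of $E(\R)$ adapted to the filtration, with dual basis $\ell_i$ and $d_i=D(e_i)$. Introduce one more variable $\rho\in[1/2,1]$. As $\tau\to0$,
$$\tau^{d_i}\psi(\rho\tau,p)e_i\longrightarrow\rho^{-d_i}\phi_i(p).$$
The $\phi_i$ with a given value of $d_i$ are linearly independent, since the basis is adapted. So all the limits are linearly independent functions of $(\rho,p)$. Hence (G) applies to the squared norms of the combinations $\sum x_i\tau^{d_i}\psi(\rho\tau,p)e_i$ with $\max|x_i|=1$ and $0\le\tau\le\tau_0$. We obtain a ball $B'$ such that the functions $\|\psi(\rho\tau,p)w\|$ are uniformly good on $3^nB'$. By compactness,
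$$\sup_{(\rho,p)\in B'}\|\psi(\rho\tau,p)w\|\gg\max_i|\ell_i(w)|\tau^{-d_i}.$$
By Step 2 and Lemma \ref{schmidt}, the right side is at least $\tau^\ep$ for small $\tau$ and integral $w\ne0$. By (KM) and Lemma \ref{mahler}, on half of $B'$ we have
$$\psi(\rho\tau,p)=k\gamma,\qquad\gamma\in\Gamma,\quad\|k\|\ll\tau^{-n\ep}.$$

{\it Step 4: counting.} Fix $\rho$ for which this holds on a set of $p$ of measure $\gg1$. The corresponding points $\psi(\rho\tau,p)$ form a set of Haar measure $\gg\tau^{-\delta(s)}$ in $G^+$. This set maps to $G^+/\Gamma_0$ with bounded multiplicity, because $h(u)$ is bounded. The elements $\gamma$ which occur satisfy $|\gamma x_0|\le\tau^{-\lambda(s)-C\ep}$, and the elements $k$ lie in a subset of $G^+$ of measure at most $\tau^{-C\ep}$. Here $\tau$ is small and $C$ is independent of $\ep$. Since $\Gamma_0$ has finite index in $\Gamma\cap H$, we get
$$N(\tau^{-\lambda(s)-C\ep})\gg\tau^{-\delta(s)+C\ep}$$
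for all small $\tau$, and the proposition follows.
\end{proof}

Theorem \ref{exponent} follows from Propositions \ref{upper} and \ref{lower}.

\section{A mass formula for stabilizers with characters}\label{sec.mass}

In this section we work over $F$. The group $G$ is semi-simple and simply connected, with $G'(F_\infty)$ non-compact for every $F$-simple factor $G'$, and $\Gamma=G(F)\cap K$.

The stabilizer $H_x$ of $x\in X(F)$ is an inner form of $H$, so it has the same character module. Let $\nu_x$ and $\nu_G$ be the Tamagawa measures of $H_x$ and $G$, with components matching $d_v$ and $d_{\infty_F}$. Let $A_x$ be the maximal $\Q$-split central torus of $R_{F/\Q}H_x$. We identify $A_x^+$ with $\fa$ by $h\mapsto(\chi\mapsto\log|\chi(h)|_{\A_F})$. The Tamagawa number $\tau(H_x)$ is the volume of $H_x(\A_F)/A_x^+H_x(F)$. Put
$$m(x)=\vol\big(H_x(F_\infty)/A_x^+(\Gamma\cap H_x)\big),\qquad m_G=\vol(G(F_\infty)/\Gamma).$$

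\begin{prop}\label{mass} For every integrable function $\phi$ on $X(F_\infty)$,
$$\sum_{x\in\Gamma\backslash\X(o_F)}\frac{m(x)}{m_G}\int_{G(F_\infty)x}\phi\,d_{\infty_F}=\sum_{\xi\in Br(X)/Br(F)}\Big(\prod_{v<\infty_F}N_v(\X,\xi)\Big)\int_{X(F_\infty)}\phi\,\xi\,d_{\infty_F}.$$
\end{prop}

\begin{proof} Let $i(x)$ be the order of the kernel of $H^1(F,H_x)\to\prod_vH^1(F_v,H_x)$. We use the following known results.
\begin{itemize}
\item $G(\A_f)=KG(F)$, the Hasse principle holds for $G$, and $\tau(G)=1$ (see \cite{PR} and \cite{Ko}). In particular $m_G\,\nu_G(K)=1$, and $X(F)\cap G(\A_F)x$ consists of $i(x)$ orbits of $G(F)$.
\item $Br(X)/Br(F)\cong Pic(H_x)$ and $X(\A_F)^{Br(X)}=G(\A_F)X(F)$ (Proposition 2.10 and \S3 in \cite{CTX}).
\item $\tau(H_x)=\sharp Pic(H_x)/i(x)$ (Theorem 10.1 in \cite{Sa}).
\end{itemize}

The set $X(F_\infty)\times\prod_{v<\infty_F}\X(o_{F_v})$ is a finite union of open orbits $O=O_\infty\times O_f$ of $G(F_\infty)\times K$. By the above, those which contain a rational point make up its Brauer-Manin set. The rational points of such an $O$ fall into $i(x)$ classes under $G(F)$, where $x$ is any one of them.

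Consider the class of $x$, and put $K_x=K\cap H_x(\A_f)$. Write $h\in H_x(\A_f)$ as $k^{-1}g$ with $k\in K$ and $g\in G(F)$. Then $h\mapsto x'=gx$ induces a bijection from $K_x\backslash H_x(\A_f)/H_x(F)$ onto the set of $\Gamma$-orbits in the class. Since $H_x(F)\cap h^{-1}K_xh=g^{-1}(\Gamma\cap H_{x'})g$, the double coset of $h$ contributes $\nu_x(K_x)m(x')$ to $\tau(H_x)$. Therefore
$$\sum_{x'}\frac{m(x')}{m_G}=\tau(H_x)\frac{\nu_G(K)}{\nu_x(K_x)}=\tau(H_x)\vol(O_f).$$
Now sum over the classes and over $O$. The left side of the proposition becomes $\sharp(Br(X)/Br(F))$ times the integral of $\phi$ over the Brauer-Manin set. By orthogonality of characters this is the right side.
\end{proof}

\section{Counting via equi-distribution}\label{sec.main}

We return to $\Q$. Let $G=G_0$ be reductive, and let $H$ be a connected reductive subgroup satisfying (\ref{cpt}). Equivalently, $Z_G(H)(\R)$ is compact modulo the center of $H(\R)$. Let $A$ be the maximal split central torus of $H$, and put $\fa={\rm Lie}(A^+)$ and $r=\dim A$. Then $H^+=A^+\times H_0^+$, and
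\begin{equation}\label{split}\text{every $\Q$-split torus of $G$ which centralizes $H$ lies in $A$.}\end{equation}
Fix Haar measures, and put $m_G=\vol(G^+/\Gamma)$ and $m_H=\vol(H^+/A^+(\Gamma\cap H^+))$. For a reductive $\Q$-subgroup $L$, let $\mu_L$ be the Haar measure on the closed orbit $L^+\Gamma/\Gamma$. It may be infinite. Convergence of measures is tested on $C_c(G^+/\Gamma)$, and $[\mu_i]\to[\mu]$ means that suitable positive multiples of $\mu_i$ converge to $\mu$.

Our input from dynamics is the following extension of \cite{EMS}. It is contained in Theorems 1.3, 1.5 and 1.7 of the arXiv version of \cite{Z1}, and it needs only (\ref{split}).

\begin{thm}[Zhang]\label{zhang} 1). There is a representation $W$ with the following property. Let $\eta>0$, let $O\subset H^+$ be bounded and open, and let $\mu_O$ be the restriction of $\mu_H$ to $O\Gamma/\Gamma$. Then the measures $g\mu_O$, where $\|gw\|\ge\eta$ for all non-zero $H$-eigenvectors $w\in W(\Z)$, form a tight family.

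2). Every sequence in $\Gamma$ has a subsequence $\gamma_i$ such that $[\gamma_i\mu_H]\to[\mu_L]$, where $L$ is a connected reductive $\Q$-subgroup containing all $\gamma_iH\gamma_i^{-1}$.
\end{thm}

Let $M=Z_G(A)$. By (\ref{split}), its maximal split central torus is $A$. If a parabolic $\Q$-subgroup contains $H$, then so does one of its Levi $\Q$-subgroups. That Levi subgroup is the centralizer of a split torus, so it contains $M$. Thus the set $\mathcal P$ of maximal parabolic $\Q$-subgroups containing $H$ is the finite set of those containing $M$. Define integral vectors $w_P$ and $\chi_P\in\fa^*$ as in the introduction. Opposite parabolics have opposite $\chi_P$. If $Q$ is a parabolic $\Q$-subgroup with Levi subgroup $M$, then the $\chi_P$ with $P\supset Q$ are positive multiples of its fundamental weights. The cones which they span cover $\fa^*$ as $Q$ varies.

For $C\in\R$ and $g\in G^+$ define the bounded polytope
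$$\Omega_C(g)=\{u\in\fa:\ \chi_P(u)+\log\|gw_P\|\ge-C\ \text{ for all }P\in\mathcal P\}.$$
Its volume $|\Omega_C(g)|$ depends only on $gH$.

\begin{lem}\label{eigen} Given $C$ and a representation $W$, one has $\|ge^uw\|\gg1$ uniformly for $g\in G^+$, $u\in\Omega_C(g)$ and non-zero $H$-eigenvectors $w\in W(\Z)$. Moreover, there is $C_0$ such that $\Omega_{C_0}(g)$ is never empty.
\end{lem}

\begin{proof} Suppose that $0\in\overline{M_0w}$. By Kempf's theorem \cite{Ke}, the stabilizer of $w$ in $M_0$ lies in the parabolic subgroup of a non-trivial $\Q$-cocharacter of $M_0$. This stabilizer contains the reductive group $H_0$. So $H_0$ lies in a Levi $\Q$-subgroup, and it centralizes a non-trivial split torus of $M_0$. This contradicts (\ref{split}), because $A\cap M_0$ is finite. Hence one of a fixed finite set of homogeneous $M_0$-invariants with integer coefficients is non-zero at $w$. It follows that $\|mw\|\gg1$ uniformly for $m\in M_0^+$.

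Let $\chi$ be the $A$-weight of $w$. For $Q$ as above write $g=knme^{u'}$, with $k$ in a fixed compact set, $n$ in the unipotent radical of $Q$, and $m\in M_0^+$. The $\chi$-component of $nmw$ is $mw$. Therefore
$$\|ge^uw\|\gg e^{\chi(u+u')},\qquad\text{and}\qquad\|ge^uw_P\|\asymp e^{\chi_P(u+u')}\ \text{ for }P\supset Q.$$
Choosing $Q$ such that $\chi$ is a non-negative combination of these $\chi_P$ gives the first assertion. For the second, fix any $Q$, take $u=-u'$, and apply the first inequality to every $w_P$.
\end{proof}

\begin{lem}\label{massbound} 1). For each compact $\mathcal K\subset G^+/\Gamma$ there is $C$ such that $g\mu_H(\mathcal K)\le m_H|\Omega_C(g)|$ for all $g$.

2). For each $C$ and $\ep>0$ there is a compact $\mathcal K$ such that $g\mu_H(\mathcal K)\ge(1-\ep)m_H|\Omega_C(g)|$ for all $g$.
\end{lem}

\begin{proof} If $ge^uh\Gamma\in\mathcal K$ with $h\in H_0^+$, then $\|ge^uw_P\|=\|ge^uhw_P\|\gg_{\mathcal K}1$. This gives 1).

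For 2), take $O=e^{B}O_0$, where $B\subset\fa$ has volume one and the image of $O_0$ in $H_0^+/(\Gamma\cap H^+)$ has measure at least $(1-\ep/2)m_H$. By Lemma \ref{eigen} and Theorem \ref{zhang}, there is $\mathcal K$ with $ge^u\mu_O(\mathcal K)\ge(1-\ep)m_H$ for all $u\in\Omega_C(g)$. Integrate over $u$ and use $\int_\fa e^u\mu_O\,du\le\mu_H$.
\end{proof}

\begin{lem}\label{limit} Every sequence in $G^+$ has a subsequence $g_i$ for which there are a connected reductive $\Q$-subgroup $L\supset H$ and $c\in G^+$ with
$$g_iL^+\to cL^+\quad\text{and}\quad[g_i\mu_H]\to[c\mu_L].$$
For a rational $H$-fixed vector $w$, the sequence $g_iw$ is bounded if and only if $L$ fixes $w$.
\end{lem}

\begin{proof} By the last two lemmas, $g_i=c_i\gamma_ih_i$ with $c_i$ bounded, $\gamma_i\in\Gamma$ and $h_i\in H^+$. We may assume that $c_i$ converges and that $[\gamma_i\mu_H]\to[\mu_{L'}]$ as in Theorem \ref{zhang}. Let $w'$ be an integral vector with closed orbit and stabilizer $L'$. Then $\gamma_i^{-1}w'$ is an integral point of the fixed locus $(Gw')^H$.

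Since $H$ is reductive, the tangent space of this locus at any point is the image of $\fg^H={\rm Lie}\,Z_G(H)$. So its real points form finitely many open $Z_G(H)(\R)$-orbits. These are compact by (\ref{cpt}). Thus we may assume that $\gamma_i^{-1}w'$ is constant. Then $\gamma_1^{-1}\gamma_i$ lies in $L=\gamma_1^{-1}L'\gamma_1\supset H$, and after passing to a further subsequence it lies in $L^+$. Replace $c_i$ by $c_i\gamma_1$ and $\gamma_i$ by $\gamma_1^{-1}\gamma_i$. This gives the first assertion, with $\gamma_i\in L^+$.

If $L$ fixes $w$, then $g_iw=c_iw$ is bounded. Conversely, if $g_iw$ is bounded, then $\gamma_iw$ is a constant $w''$ along a subsequence. The measures $\gamma_i\mu_H$ are then supported on the closed set $\{g\Gamma:g^{-1}w''\in\Gamma w\}$, and so is $\mu_L$. As $\Gamma w$ is discrete, $L^+$ fixes $w''$. Hence $w=w''$ is fixed by $L$.
\end{proof}

We next describe $\Omega_C(g)$ by $H$-fixed vectors. Let
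$$\mathcal N=\{n\in\R_{\ge0}^{\mathcal P}:\ \textstyle\sum n_P\chi_P=0\}.$$
This rational cone contains $(1,\dots,1)$, so it spans the space of all linear relations among the $\chi_P$. For integral $n\in\mathcal N$ the vector $w_n=\bigotimes w_P^{\otimes n_P}$ is fixed by $H$, and $\log\|gw_n\|=\sum n_P\log\|gw_P\|$. Suppose that real numbers $\ell_P$ satisfy $\sum n_P\ell_P=\log\|gw_n\|+O(1)$ for a finite set of integral generators $n$ of $\mathcal N$. Then $(\log\|gw_P\|-\ell_P)_P$ is within bounded distance of the image of $\fa$. Hence a translate of $\Omega_C(g)$ is given by inequalities
\begin{equation}\label{shape}\chi_P(u)+\ell_P\ge-C+O(1)\qquad(P\in\mathcal P).\end{equation}

Call a continuous path $(x_R)_{R\ge0}$ in $G^+/H^+$ {\it regular} if, for each non-zero rational $H$-fixed vector $w$, there is $d(w)\in\R$ such that $e^{-Rd(w)}x_Rw$ has a non-zero limit as $R\to\infty$.

\begin{prop}\label{ray} For a regular path there are a connected reductive $\Q$-subgroup $L\supset H$ and an integer $r'\ge0$ such that $x_R$ converges in $G^+/L^+$, and $R^{-r'}x_R\mu_H$ converges to a non-zero measure. If $L=G$, then for every $C$
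$$|\Omega_C(x_R)|^{-1}\,x_R\mu_H\longrightarrow\frac{m_H}{m_G}\,\mu_G.$$
\end{prop}

\begin{proof} Apply Lemma \ref{limit} along any sequence $R_i\to\infty$. The resulting group $L$ is reductive, so it is the stabilizer of a rational vector $w_L$ with closed orbit. Hence $L$ is the common stabilizer of all $w$ with $d(w)\le0$, and it does not depend on the sequence. By regularity $x_Rw_L$ converges. As $G^+/L^+\to G^+w_L$ is a finite covering and the path is continuous, $x_R$ converges to a point $cL^+$.

The maximal split central torus $A_L$ of $L$ lies in $A$ by (\ref{split}). So we can write $x_R=c_Rl_RH^+$ with $c_R\to c$ and $l_R\in L_0^+$. Lemma \ref{limit} gives $[l_R\mu_H]\to[\mu_L]$. Put $H'=(H\cap L_0)^\circ$. The measures $l_R\mu_H$ and $\mu_L$ are the products of $l_R\mu_{H'}$ and $\mu_{L_0}$ with Haar measure on $A_L^+$. Thus $\alpha_R^{-1}l_R\mu_{H'}\to\mu_{L_0}$ for some $\alpha_R>0$, and it remains to find $\alpha_R$.

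The pair $(L_0,H')$ satisfies the assumptions of this section. Let $\Omega'_C$ and $\mathcal N'$ be its polytopes and its cone, and put $r'=r-\dim A_L$. For integral $n\in\mathcal N'$ the vector $w_n$ lies in a tensor product of exterior powers of ${\rm Lie}(L_0)\subset\fg$. It is fixed by $H$, but not by $L$ unless $n=0$. Hence $d(w_n)>0$ for $n\neq0$. Also
$$\log\|l_Rw_n\|=R\,d(w_n)+O(1).$$
So $d(w_n)$ is additive in $n$, and $d(w_n)=\sum n_P\ell_P$ for some real $\ell_P$. This linear form is positive on $\mathcal N'\setminus\{0\}$. By linear programming duality the strict inequalities $\chi_P(u)+\ell_P>0$ have a common solution. They therefore define an $r'$-dimensional polytope of some volume $\beta>0$. By (\ref{shape}), $|\Omega'_C(l_R)|\sim\beta R^{r'}$ for every $C$.

The measure $\mu_{L_0}$ has finite mass $m_{L_0}$. The two parts of Lemma \ref{massbound}, applied to $(L_0,H')$, now give $m_{L_0}\alpha_R\sim m_{H'}\beta R^{r'}$. Both assertions follow.
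\end{proof}

Now let $G$ be semi-simple, and let $X=Gx_0$ be closed with stabilizer $H$. Put $m(x_0)=\vol\big((H(\R)\cap G^+)/A^+(\Gamma\cap H)\big)$ and
$$V_C(T)=\int_{x\in G^+x_0,\ |x|\le T}|\Omega_C(x)|\,dx,$$
where $dx$ is the quotient measure.

\begin{thm}\label{orbit} Suppose that $G^+x_0$ is not compact. Then $N(T)\sim cT^a(\log T)^b$ with $c>0$, $a\in\Q_{>0}$ and $b\in\Z_{\ge0}$, and $V_C(T)\ll_CN(T)$. Moreover, at least one of the following holds.

(i) $N(T)\sim\dfrac{m(x_0)}{m_G}V_C(T)$ for every $C$.

(ii) There are a connected reductive $\Q$-subgroup $L$ with $H\subsetneq L\subsetneq G$ and finitely many $\gamma_i\in\Gamma$, such that $\bigcup\gamma_iLx_0$ contains $\gg N(T)$ of the points counted by $N(T)$.
\end{thm}

\begin{proof} Let $\Gamma_1=\Gamma\cap H^+$. For $f\in C_c(G^+/\Gamma)$, unfolding gives
\begin{equation}\label{unfold}
J_f(T):=\int f(g)\,\sharp\{\gamma\in\Gamma/\Gamma_1:|g\gamma x_0|\le T\}\,dg=\int_{x\in G^+/H^+,\ |xx_0|\le T}x\mu_H(f)\,dx.
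\end{equation}
Apply Lemma \ref{chart} to $X$, with the inclusion $X\to V$ and the maps $gx_0\mapsto gw_n$ for generators $n$ of $\mathcal N$. Lift the charts to the finite covering $G^+/H^+$. Let $\lambda$ and $h$ belong to the inclusion. All coefficients $\lambda_i$ are positive, because $X$ is closed. Let $a$ be the maximum of $\delta_i/\lambda_i$ over all charts and all $i$.

{\it Step 1: $a>0$.} Since $G^+x_0$ is not compact, some unipotent one-parameter subgroup $u(t)$ moves $x_0$. Let $U$ be a small neighborhood of $x_0$ in $G^+x_0$. For $x\in U$ the polynomial $u(t)x$ has linear coefficient bounded away from $0$. So every trajectory spends a bounded time in $U$, and $\vol(\bigcup_{0\le t\le R}u(t)U)\gg R$. Hence the volume of $\{|x|\le T\}$ is at least a positive power of $T$. By Lemma \ref{chart} this forces $a>0$.

{\it Step 2: a uniform bound.} Fix a chart. By Lemma \ref{eigen} we have $\|gw_n\|\gg1$, so $\log\|gw_n\|$ is a non-negative linear form in $s$ up to $O(1)$. Thus (\ref{shape}) holds with linear forms $\ell_P(s)$. The polytopes
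$$\Pi(s)=\{u\in\fa:\ \chi_P(u)+\ell_P(s)\ge0\ \text{ for all }P\}$$
are non-empty by Farkas' lemma. For large $C$, Hoffman's bound shows that $|\Omega_C|$ is comparable to the volume of the $1$-neighborhood of $\Pi(s)$. In particular $|\Omega_C|\ll(1+|s|)^r$.

Let $I=\{i:\delta_i=a\lambda_i\}$ and $j=\sharp I$. If $j=0$, the chart contributes $O(T^{a-\ep})$ to $V_C$ for some $\ep>0$, and likewise to $J_f$ by Lemma \ref{massbound}. If $j>0$, write $s=R\theta+s'$, where $s'$ is supported off $I$ and $\theta$ lies in the open simplex $\{\theta\in\R_{>0}^I:\lambda(\theta)=1\}$. Since $\Pi$ is homogeneous and $\Pi(s_1)+\Pi(s_2)\subset\Pi(s_1+s_2)$, the dimension $r'$ of $\Pi(\theta)$ does not depend on $\theta$. The Hausdorff distance between $\Pi(s)$ and $R\,\Pi(\theta)$ is $O(|s'|)$. With Lemma \ref{massbound} we obtain
\begin{equation}\label{dom}|\Omega_C(x)|+|x\mu_H(f)|\ll(1+R)^{r'}(1+|s'|)^r.\end{equation}
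Call $f\ge0$ large if $f\ge1$ on a sufficiently large fixed compact set. For large $f$ the same lemma gives $x\mu_H(f)\gg_\theta R^{r'}$.

For fixed $(\theta,s',z)$ the path $x_R=\kappa(e^{-R\theta-s'},z)$ is regular by Lemma \ref{chart}, 2). By the two bounds just proved, its exponent in Proposition \ref{ray} is $r'$. Let $\nu_{\theta,s',z}=\lim R^{-r'}x_R\mu_H$.

{\it Step 3: integration.} Normalize $d\theta$ by $ds=R^{j-1}dR\,d\theta\,ds'$, and substitute $R=\log(T+1)-\lambda(s')+y$. The condition $|xx_0|\le T$ becomes $e^yh\le1$, and
$$e^{\delta(s)}=(T+1)^a\,e^{ay}\,e^{\delta(s')-a\lambda(s')}.$$
The last factor decays exponentially in $s'$, and $y$ is bounded above. By (\ref{dom}) and dominated convergence, the contribution of the chart to (\ref{unfold}), divided by $T^a(\log T)^{j-1+r'}$, tends to
\begin{equation}\label{const}\frac1a\int\nu_{\theta,s',z}(f)\,\big(\varrho\,\omega\,h^{-a}\big)\big|_{t_I=0}\ e^{\delta(s')-a\lambda(s')}\,d\theta\,ds'\,dz.\end{equation}
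This is positive for large $f$. Let $b$ be the maximum of $j-1+r'$ over the charts with $j>0$, and call the charts which attain it dominant. Then $J_f(T)/(T^a(\log T)^b)$ has a limit $\Lambda(f)$, which is positive for large $f$. Similarly $V_C(T)\ll T^a(\log T)^b$.

Let $\iota=[\Gamma\cap H:\Gamma_1]$. If $f\ge0$ has integral one and is supported close enough to the identity coset, then
$$\iota N(e^{-\ep}T)\le J_f(T)\le\iota N(e^\ep T).$$
Hence $N(T)/(T^a(\log T)^b)$ has a finite limit $c$, and $\iota c$ is the limit of $\Lambda(f)$ as the support shrinks. For any $f$ one has $J_f(T)\ll N(C_fT)$. Taking $f$ large gives $c>0$.

{\it Step 4: the alternative.} In the dominant charts consider the set of $(\theta,s',z)$ at which $\varrho|_{t_I=0}>0$ and the group $L$ of Proposition \ref{ray} is not $G$. Suppose first that this set is null. By that proposition, Step 3 applies to $|\Omega_C(x)|$ in place of $x\mu_H(f)$ and gives
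$$J_f(T)=\frac{m_H}{m_G}\,\mu_G(f)\,[H(\R)\cap G^+:H^+]\,V_C(T)+o(T^a(\log T)^b).$$
Since $m_H[H(\R)\cap G^+:H^+]=\iota\,m(x_0)$, we get (i).

Suppose next that the set is not null. There are only countably many $\Q$-subgroups. So there are one $L\ne G$ and one relatively compact open set $\mathcal C\subset G^+/L^+$ such that the paths converge to points of $\mathcal C$ on a subset of positive measure. Here $L\ne H$, since the paths go to infinity. Take $f$ large. By Fatou's lemma, the part of (\ref{unfold}) where $xL^+\in\mathcal C$ is $\gg T^a(\log T)^b$. On the left side of (\ref{unfold}) this part counts elements $\gamma$ with $|\gamma x_0|\ll T$ and $\gamma w_L$ bounded. They lie in finitely many cosets $\gamma_iL$, and (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}] Condition (\ref{cpt}) does not depend on the base point. Apply Theorem \ref{orbit} to $R_{F/\Q}G$ and to each of the finitely many $\Gamma$-orbits in $\X(o_F)$. An orbit inside a compact $G^+x$ is finite. This proves 1).

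In 2) the group $G(F_\infty)$ is connected. No orbit $G(F_\infty)x$ with $x\in X(F)$ is compact, for otherwise $H_x(F_\infty)$ would contain all unipotent elements, and then $H_x=G$. Parabolic $F$-subgroups containing $H_x$ correspond to equivariant $F$-maps from $X$ to flag varieties, and hence to those containing $H$. The point $x$ lifts to $(G/H^1)(F)$. It follows that the inequalities defining $\varpi$ agree up to $O(1)$ with those defining $\Omega_0$ for $R_{F/\Q}H_x$. So $|\Omega_{-C}|\le\varpi\le|\Omega_C|$ on $G(F_\infty)x$ for some $C$.

Apply Proposition \ref{mass} with $\phi$ the restriction of $\varpi$ to $X(F_\infty,T)$. The $\Gamma$-orbits whose growth is not maximal are negligible on both sides of the desired formula, since $V_C\ll N$. So it suffices to exclude (ii) for the other orbits. Let $\fh\subset\fl\subset\fg$ be the Lie algebras over $\Q$ of the groups in (ii).

In case (a), let $\fq=\fh^\perp$ for the Killing form, so that $[\fq,\fq]\subset\fh$. The form is non-degenerate on $\fl$. Hence $\fq=\fq'\oplus\fq''$ with $\fq'=\fl\cap\fq$ and $\fq''=\fl^\perp$. Now $[\fq',\fq'']\subset\fh\cap\fl^\perp=0$. Therefore $\fq'+[\fq',\fq']$ is a non-zero ideal of $\fg$ contained in $\fl$. This is impossible, because $\fg$ is simple over $\Q$.

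In case (b), let $\fl'\supset\fh$ be the largest $F$-subspace of $\fl$, and let $L'$ be its stabilizer in $G$. This is an $F$-subgroup containing $H_x$. The group $L(\Q)$ preserves $\fl'$, so $L\subset R_{F/\Q}L'$. If $L'=G$, then $\fl'$ is a proper ideal containing $\fh$. A complementary simple factor then centralizes $H_x$, so it is compact at infinity by (\ref{cpt}), contrary to assumption. Hence $L'\ne G$, and $\bigcup\gamma_iL'x$ is a proper closed subvariety of $X$. Thus (ii) contradicts (b).
\end{proof}

\section{Application to idempotent matrices}\label{sec.app}

The following symmetric space has $r=1$. For $k=1$ the order of growth was found in \cite{Z3}. Let $V_i$ be the volume of the unit ball in $\R^i$.

\begin{exa} Let $1\le k\le n/2$. The number of idempotent matrices of rank $k$ in $M_n(\Z)$ with Euclidean norm at most $T$ is asymptotic to
$$k\binom nk V_{k(n-k)}\,\frac{V_{n-k+1}\cdots V_n}{V_1\cdots V_k}\cdot\frac{\zeta(2)\cdots\zeta(k)}{\zeta(n-k+1)\cdots\zeta(n)}\ T^{k(n-k)}\log T.$$
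\end{exa}

\begin{proof} Here $G=SL_n$ and $H=S(GL_k\times GL_{n-k})$. So $Pic(H)=0$ and $L(s,\widehat H)=\zeta(s)$. The scheme $\X$ is an affine bundle of rank $k(n-k)$ over the Grassmannian. Counting points modulo $p$ gives
$$N_p(\X,1)=(1-p^{-1})\prod_{i=1}^k\frac{1-p^{-(n-k+i)}}{1-p^{-i}}.$$
The real points are the orthogonal conjugates of $\left(\begin{smallmatrix}1&B\\0&0\end{smallmatrix}\right)$ with $B\in M_{k,n-k}(\R)$, and the squared norm is $k+|B|^2$. The measure is $dB$ times the invariant measure on the Grassmannian, of total mass $\binom nkV_{n-k+1}\cdots V_n/(V_1\cdots V_k)$. Finally $\varpi=\frac12\log\det(1+BB^t)+O(1)$, whose mean over $|B|\le T$ is asymptotic to $k\log T$. The result follows from Theorem \ref{main}, 2).
\end{proof}

\section{Examples without an asymptotic formula}\label{sec.ex}

In this section $|\cdot|$ is the maximum norm in a rational basis, so it is multiplicative on tensor products. We first transfer a counting problem from a subgroup to $SL_n$.

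\begin{lem}\label{transfer} Let $L=L_0$ be a reductive $\Q$-subgroup of $SL_n$. Let $u$ be a rational vector in a representation of $L$ such that $l\mapsto lu$ is a closed immersion and $|lu|\ge1$ on $L(\Z)$. Suppose that
$$n(T):=\sharp\{l\in L(\Z):|lu|\le T\}\ll T^a$$
with $a>0$. Then there is a vector $x_0$ in a representation of $SL_n$, with closed orbit and trivial stabilizer, such that $N(T)=\sharp\{\gamma\in SL_n(\Z):|\gamma x_0|\le T\}$ has the following properties.

1). $N(T)\ll T^a$. Moreover $N(T)\gg T^a$ if and only if $n(T)\gg T^a$.

2). Suppose there are $T_j\to\infty$ such that $|lu|=T_j$ for $\gg T_j^a$ elements $l\in L(\Z)$. Then $\limsup N(T)/T^a>0$, and $N(T)$ is not asymptotic to a continuous function.
\end{lem}

\begin{proof} Embed the representation of $L$ in one of $SL_n$, and extend its basis. Take an integral vector $w$ with closed $SL_n$-orbit and stabilizer $L$. For a large integer $M$ put
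$$x_0=(u\otimes w^{\otimes M},\,w).$$
The orbit map is injective and proper, so the orbit is closed. For $l\in L(\Z)$ one has $|lx_0|=|w|^M|lu|$. In particular $N(|w|^MT)\ge n(T)$.

Let $y=\gamma w$ with $\gamma\in SL_n(\Z)$. Semi-algebraic functions of one variable have polynomial growth, so $y=gw$ for some $g\in SL_n(\R)$ with $\|g\|\ll|y|^{O(1)}$. Apply Lemma \ref{mahler} to $g^{-1}\gamma\in L(\R)$. It shows that $\gamma$ can be changed within $\gamma L(\Z)$ so that $\|\gamma\|\ll|y|^{O(1)}$. Then $|\gamma lx_0|\ge c_1|y|^{M-C}|lu|$, with $c_1>0$ and $C$ independent of $M$. Hence
$$N(c_1T)\le\sum_{y\in SL_n(\Z)w}n(T|y|^{C-M}).$$
Take $M$ so large that $\sum|y|^{a(C-M)}$ converges. Then $N(T)\ll T^a$. Each term is at most $n(T)$. So if $n(T)/T^a\to0$ along a sequence, then $N(c_1T)/T^a\to0$ along it by dominated convergence. This proves 1). In 2), the function $N$ jumps by a fixed proportion of its value at each $|w|^MT_j$.
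\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}] In both examples $\X=SL_n$ over $\Z$, embedded by $g\mapsto gx_0$.

1). Let $E=\Q(\sqrt2)\subset\R$ and $q=x^2+y^2-\sqrt2z^2$. Let $S$ be the norm one torus of $E$, and let $L=S\times R_{E/\Q}SO(q)$ act on $E^3=\Q^6$. Then $L(\Z)$ consists of the products $t\delta$, with $t$ a unit of norm one and $\delta\in SO(q)(o_E)$. The latter group is a cocompact lattice in $SO(2,1)$ and is bounded at the other real place. So it has $\asymp R$ elements with $\|\delta\|\le R$.

Take $u=(I_6,C)\in M_6\oplus E$, where $L$ acts on $M_6$ by left multiplication and on $E$ through $S$, and $C$ is a large integer. Then
$$|t\delta u|\asymp\max(|t|\,\|\delta\|,\ |t|^{-1}),$$
where $|t|$ is the real absolute value. Hence $n(T)\ll\sum_{|t|\gg1/T}T/|t|\ll T^2$. If $|t|<1$ and $\|\delta\|\le|t|^{-2}$, the norm is attained on the second component. It is then $\asymp|t|^{-1}$ and independent of $\delta$. So Lemma \ref{transfer}, 2) applies with $a=2$.

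In that lemma keep $M_6$ as a summand of the representation of $SL_6$. Let $G=SL_6\times R_{E/\Q}Spin(q)$, where the second factor acts on $M_6$ by $m\mapsto m\delta^{-1}$ and trivially on the other spaces. Then $(g,\delta)x_0=g\delta^{-1}x_0$. So the orbit is unchanged, and $H$ is the graph of $R_{E/\Q}Spin(q)\to SL_6$. By Schur's lemma $Z_G(H)^\circ=S$. Thus $\dim N_G(H)/H=1$.

\medskip

2). Let $E=\Q(\beta)\subset\R$. Let $D$ be a quaternion algebra over $E$ which splits at this real place and at no other real place. Embed $L=R_{E/\Q}SL_1(D)\times SL_2$ in $SL_n$ by its action on $\mathcal O\oplus\Z^2$, where $\mathcal O$ is an order of $D$. Then $L(\Z)=\Delta\times SL_2(\Z)$, where $\Delta$ is a cocompact lattice in $SL_2(\R)$. It has $\asymp R^2$ elements of operator norm at most $R$, for $R\ge1$.

Put $\mathbf b=(\beta,1)^t\in E^2$ and
$$u=(1\otimes\mathbf b\otimes\mathbf b,\ C\,I_2\otimes I_2,\ I_2)\in(D\otimes_EE^2\otimes_EE^2)\oplus(M_2\otimes M_2)\oplus M_2.$$
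The orbit map is a closed immersion. Since $\Delta$ is bounded at the other real places,
$$|(\delta,g)u|\asymp\max(\|\delta\|\,|g\mathbf b|^2,\ |g|^2).$$
If $C$ is large, the norm equals $C|g|^2$ whenever $\|\delta\|\,|g\mathbf b|^2\le|g|^2$. Up to constant factors in the argument, $n(Q^2)$ is therefore the number $n'(Q)$ of pairs with $|g|\le Q$ and $\|\delta\|\le Q^2|g\mathbf b|^{-2}$. Put
$$\rho(Q)=\min\{Q|g\mathbf b|:\ g\in SL_2(\Z),\ |g|\le Q\}.$$
Since $1=\det g\le2|g|\,|g\mathbf b|$, one has $\rho(Q)\ge1/2$.

If $|g|\le Q$ and $Q|g\mathbf b|\le R$, the rows of $g$ lie in the parallelogram $|x|\le Q$, $|x\beta+y|\le R/Q$, of area $4R$. A symmetric convex body which contains a basis of $\Z^2$ has at most a constant times its area of lattice points. So there are $O(R^2)$ such $g$. Summing $Q^4|g\mathbf b|^{-4}$ dyadically, we get for large $Q$
$$Q^8\rho(Q)^{-4}\ll n'(Q)\ll Q^8\rho(Q)^{-2}.$$
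Thus $n(T)\ll T^4$, and $n(T)\gg T^4$ if and only if $\rho$ is bounded.

Let $p_j/q_j$ be the convergents of $\beta$. Let $g_j\in SL_2(\Z)$ have rows $(q_j,-p_j)$ and $\pm(q_{j-1},-p_{j-1})$. Then $|g_j|\asymp q_j$ and $|g_j\mathbf b|\le1/q_j$. So $\rho$ is bounded if $q_{j+1}/q_j$ is bounded. Conversely, let $|g|\le Q=q_{j+1}/2$. One row $(x,y)$ of $g$ is not proportional to $(q_j,-p_j)$, so
$$1\le|q_j(x\beta+y)-x(q_j\beta-p_j)|\le q_j|g\mathbf b|+\tfrac12.$$
Hence $\rho(Q)\ge q_{j+1}/(4q_j)$. Therefore $\rho$ is bounded if and only if the partial quotients of $\beta$ are bounded.

Finally, there are $\gg q_j^8$ elements $\delta$ with $\|\delta\|\le|g_j|^2|g_j\mathbf b|^{-2}$. For all of them $|(\delta,g_j)u|=C|g_j|^2\asymp q_j^2$. So Lemma \ref{transfer}, 2) applies with $a=4$. It shows that $N(T)$ is not asymptotic to a continuous function, and that $N(T)\asymp T^a(\log T)^b$ is possible only for $a=4$ and $b=0$. Lemma \ref{transfer}, 1) completes the proof.
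\end{proof}

\begin{thebibliography}{BHM}

\bibitem[Ar]{Ar} J. Arthur, The characters of discrete series as orbital integrals, Invent. Math. 32 (1976), 205--261.

\bibitem[BO]{BO} Y. Benoist and H. Oh, Effective equidistribution of $S$-integral points on symmetric varieties, Ann. Inst. Fourier 62 (2012), 1889--1942.

\bibitem[BKM]{BKM} V. Bernik, D. Kleinbock and G. A. Margulis, Khintchine-type theorems on manifolds: the convergence case for standard and multiplicative versions, Int. Math. Res. Not. (2001), 453--486.

\bibitem[BHM]{BHM} A. Bia{\l}ynicki-Birula, G. Hochschild and G. D. Mostow, Extensions of representations of algebraic linear groups, Amer. J. Math. 85 (1963), 131--144.

\bibitem[Bo]{Bo} A. Borel, Introduction aux groupes arithm\'etiques, Hermann, 1969.

\bibitem[BHC]{BHC} A. Borel and Harish-Chandra, Arithmetic subgroups of algebraic groups, Ann. of Math. 75 (1962), 485--535.

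\bibitem[BR]{BR} M. Borovoi and Z. Rudnick, Hardy-Littlewood varieties and semisimple groups, Invent. Math. 119 (1995), 37--66.

\bibitem[BS]{BS} E. Breuillard and N. de Saxc\'e, A subspace theorem for manifolds, arXiv:2101.04055.

\bibitem[CD]{CD} L. Cai and T. Deng, Distributions of integral points and Dedekind zeta values, arXiv:2512.16462.

\bibitem[CLT]{CLT} A. Chambert-Loir and Y. Tschinkel, Igusa integrals and volume asymptotics in analytic and adelic geometry, Confluentes Math. 2 (2010), 351--429.

\bibitem[CTX]{CTX} J.-L. Colliot-Th\'el\`ene and F. Xu, Brauer-Manin obstruction for integral points of homogeneous spaces and representation by integral quadratic forms, Compos. Math. 145 (2009), 309--363.

\bibitem[DRS]{DRS} W. Duke, Z. Rudnick and P. Sarnak, Density of integer points on affine homogeneous varieties, Duke Math. J. 71 (1993), 143--179.

\bibitem[EM]{EM} A. Eskin and C. McMullen, Mixing, counting, and equidistribution in Lie groups, Duke Math. J. 71 (1993), 181--209.

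\bibitem[EMS]{EMS} A. Eskin, S. Mozes and N. Shah, Unipotent flows and counting lattice points on homogeneous varieties, Ann. of Math. 143 (1996), 253--299.

\bibitem[Ho]{Ho} A. J. Hoffman, On approximate solutions of systems of linear inequalities, J. Res. Nat. Bur. Standards 49 (1952), 263--265.

\bibitem[Ke]{Ke} G. Kempf, Instability in invariant theory, Ann. of Math. 108 (1978), 299--316.

\bibitem[KM]{KM} D. Kleinbock and G. A. Margulis, Flows on homogeneous spaces and Diophantine approximation on manifolds, Ann. of Math. 148 (1998), 339--360.

\bibitem[Ko]{Ko} R. Kottwitz, Tamagawa numbers, Ann. of Math. 127 (1988), 629--646.

\bibitem[OS]{OS} H. Oh and N. Shah, Limits of translates of divergent geodesics and integral points on one-sheeted hyperboloids, Israel J. Math. 199 (2014), 915--931.

\bibitem[PR]{PR} V. Platonov and A. Rapinchuk, Algebraic groups and number theory, Academic Press, 1994.

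\bibitem[Sa]{Sa} J.-J. Sansuc, Groupe de Brauer et arithm\'etique des groupes alg\'ebriques lin\'eaires sur un corps de nombres, J. reine angew. Math. 327 (1981), 12--80.

\bibitem[Sc]{Sc} W. M. Schmidt, Diophantine approximation, Lecture Notes in Math. 785, Springer, 1980.

\bibitem[SZ]{SZ} U. Shapira and C. Zheng, Limiting distributions of translates of divergent diagonal orbits, Compos. Math. 155 (2019), 1747--1793.

\bibitem[TTT]{TTT} R. Takloo-Bighash, S. Tanimoto and Y. Tschinkel, Manin's conjecture for equivariant compactifications of algebraic groups and homogeneous spaces, arXiv:2612.37749.

\bibitem[WX]{WX} D. Wei and F. Xu, Counting integral points in certain homogeneous spaces, arXiv:1211.2286.

\bibitem[XZ]{XZ} F. Xu and R. Zhang, Counting integral points on indefinite ternary quadratic equations over number fields, arXiv:2103.10707.

\bibitem[Z0]{Z0} R. Zhang, Limiting distribution of translates of the orbit of a maximal $\Q$-torus from identity on $SL_N(\R)/SL_N(\Z)$, Math. Ann. 375 (2019).

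\bibitem[Z1]{Z1} R. Zhang, Translates of homogeneous measures associated with observable subgroups on some homogeneous spaces, Compos. Math. 157 (2021); arXiv:1909.02666.

\bibitem[Z2]{Z2} R. Zhang, Counting integral points on some homogeneous varieties with large reductive stabilizers, arXiv:2012.00178.

\bibitem[Z3]{Z3} R. Zhang, Asymptotics of integral points, equivariant compactifications and equidistributions for homogeneous spaces, arXiv:2408.02325.

\end{thebibliography}

\end{document}
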